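\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{nthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{On the norms that admit the fewest distinct distances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
    We determine the norms on $\R^d$ for which $n$ points can span only $O(n^{1/d})$ distinct distances. They are those whose unit ball has a facet, whose central section parallel to that facet has a facet, and so on down to dimension one. For every other norm, including every strictly convex norm, any $n$ points span $\Omega(n^{1/d+c})$ distances from a single point, where $c>0$ depends only on $d$. Swanepoel's conjecture on $k$-distance sets follows for these norms when $k$ is large. The main tool is an inverse theorem: in a set with few distances, a single linear functional computes the distance for many pairs.
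\end{abstract}

\maketitle

\section{Introduction} \label{s:intro}

\noindent Given a norm $\|\cdot\|$ on $\R^d$, a set $S \subseteq \R^d$ and a point $z \in S$, write
\begin{equation*}
    \Delta_z(S) := \big\{ \|x-z\| : x \in S,\ x \neq z \big\} \qquad \text{and} \qquad \Delta(S) := \bigcup_{z \in S} \Delta_z(S)
\end{equation*}
for the nonzero distances from the \textit{pin} $z$ and for all the nonzero distances in $S$. Let $D(n)$ be the least value of $|\Delta(S)|$ over sets of $n$ points. The \textit{distinct distances problem} of Erd\H{o}s \cite{erdos} asks for the order of growth of $D(n)$. For the Euclidean norm, see \cite{guthkatz} in the plane and the recent preprints \cite{tyz,openai} in higher dimensions. For a Baire typical norm, $D(n) = (1-o(1))n$ by \cite{abs}.

At the other extreme, the grid $\{0,\dots,k\}^d$ has only $k$ distances in the maximum norm, so $D(n) \lesssim n^{1/d}$ for that norm. Swanepoel \cite{swanepoel} conjectured that a set with $k$ distances in any $d$-dimensional normed space has at most $(k+1)^d$ points, with equality possible only if the unit ball is a parallelotope. He proved this for $d=2$ and for parallelotopes, and the case $k=1$ is due to Petty \cite{petty}. For large $k$, the best published general bound we know of is Polyanskii's $k^{O(3^d d)}$ \cite{polyanskii}. The survey \cite{survey} gives further background.

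This paper asks which norms share the growth rate $n^{1/d}$ of the maximum norm. In the plane the answer is known.

\begin{nthm}[\cite{swanepoel} Theorem 4, \cite{garibaldi} \S 2.2, \cite{szekely}]
    If a norm on $\R^2$ is not strictly convex, then $D(n) \sim n^{1/2}$. If it is strictly convex, then $D(n) \gtrsim n^{2/3}$.
\end{nthm}

The second statement holds because, by Sz\'ekely's crossing number argument, each distance occurs $O(n^{4/3})$ times. Better planar exponents are proved in \cite{garibaldi,macarthursheffer}. These arguments rely on the fact that two circles meet in at most two points. In higher dimensions the spheres of a strictly convex norm can intersect in complicated ways, and one distance can occur quadratically often. As far as we know, it has been open even in $\R^3$ whether strict convexity forces $D(n)/n^{1/d} \to \infty$.

\subsection{Main results} \label{ss:results} We answer the question in every dimension. A \textit{facet} of a $d$-dimensional convex body is a face of dimension $d-1$; the body need not be a polytope.

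\begin{defn}[Flagged norm] \label{def:flag}
    Every norm on a one-dimensional space is \textit{flagged}. A norm on a space of dimension $d \geq 2$ is \textit{flagged} if its unit ball has a facet such that the restriction of the norm to the linear hyperplane parallel to that facet is flagged.
\end{defn}

Polyhedral norms are flagged, as are some smooth norms. Strictly convex norms in dimension $d \geq 2$ are not, and in the plane these are the only norms that are not. A circular cylinder in $\R^3$ has facets, but its norm is not flagged.

\begin{thm} \label{thm:main}
    For every $d \geq 2$ there is $c_d > 0$ with the following property. If a norm on $\R^d$ is not flagged, then every set $S \subset \R^d$ of $n \geq 2$ points contains a point $z$ with
    \begin{equation*}
        |\Delta_z(S)| \gtrsim n^{\frac{1}{d} + c_d},
    \end{equation*}
    where the implied constant depends only on $d$. In particular, this holds for every strictly convex norm.
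\end{thm}

The hypothesis cannot be weakened, because every flagged norm attains the exponent $1/d$.

\begin{thm} \label{thm:sharp}
    If a norm on $\R^d$ is flagged, then $n^{1/d} \lesssim D(n) \leq d \, n^{1/d}$ for all $n \geq 2$.
\end{thm}

Thus $D(n) = O(n^{1/d})$ exactly for the flagged norms, and no norm has a growth exponent strictly between $1/d$ and $1/d + c_d$. Since the constants in Theorem \ref{thm:main} do not depend on the norm, it also gives the following case of Swanepoel's conjecture.

\begin{cor} \label{cor:swanepoel}
    For every $d \geq 2$ there is $k_0$ such that, for every $k \geq k_0$ and every norm on $\R^d$ that is not flagged, a set with at most $k$ distances has fewer than $(k+1)^d$ points.
\end{cor}

We do not prove the whole conjecture. For flagged norms, and for $k < k_0$, our arguments give it only up to a factor depending on $d$.

Theorem \ref{thm:main} is deduced from an inverse theorem valid for all norms. A linear functional $f$ of dual norm $1$ is said to \textit{norm} the pair $(x,w)$ if $f(x-w) = \|x-w\|$.

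\begin{defn}[Locally $k$-distance set]
    A finite set $S \subset \R^d$ is a \textit{locally $k$-distance set} if $|\Delta_z(S)| \leq k$ for every $z \in S$.
\end{defn}

\begin{thm} \label{thm:inverse}
    For every $d \geq 2$ there is $C \geq 1$ such that the following holds for every norm on $\R^d$ and all $k, K \geq 2$. Let $S$ be a locally $k$-distance set, and let $G$ be a set of at least $k^{2d}/K$ ordered pairs of distinct points of $S$. Then one functional norms at least
    \begin{equation*}
        \frac{k^{2d}}{(K \log_2 k)^{C}}
    \end{equation*}
    of the pairs in $G$.
\end{thm}

No separation or uniform distribution of $S$ is assumed. This matters, since the examples behind Theorem \ref{thm:sharp} live on $d$ widely separated scales. For evenly spread sets the conclusion is stronger. A set $E \subseteq \R^d$ is \textit{well-distributed} if it meets every cube of some fixed side length.

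\begin{cor} \label{cor:well}
    For every $d \geq 2$ there is $c_d' > 0$ with the following property. Suppose that some well-distributed $E \subseteq \R^d$ satisfies $|\Delta(E) \cap [0,R]| \leq R^{1+c_d'}$ for arbitrarily large $R$. Then almost every ray from the origin passes through a facet of the unit ball.
\end{cor}

Planar results of this kind, with any exponent below $3/2$, are due to Iosevich and {\L}aba \cite{iosevichlaba} and to Konyagin and {\L}aba \cite{konyaginlaba}. In higher dimensions, a theorem of Kolountzakis \cite{kolountzakis} shows that the unit ball is a polytope when the growth is linear in $R$.

The proof of Theorem \ref{thm:inverse} is an iteration. If no functional norms many pairs of $G$, we find a scale at which the norming functionals vary, and a direction $g$ in which they do so. We then pair many points $x$ with points $y(x)$ such that the bisector of $x$ and $y(x)$ contains a large part of $S$ and $g$ is large in the direction of $y(x)-x$. We keep the pairs $(x,w)$ with $w$ on that bisector and repeat. Each later direction of variation turns out to be almost nonpositive on $y(x)-x$. The successive partners of $x$ therefore lie in separated directions, and the process stops after a bounded number of steps.

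\subsection{Outline} \label{ss:outline} Notation and two elementary lemmas are collected in \S \ref{s:prelim}. In \S \ref{s:flat} we bound the size of a set whose differences lie close to a subspace, and in \S \ref{s:bisectors} we use this bound to find rich bisectors. Theorem \ref{thm:inverse} is proved in \S \ref{s:inverse}, and Theorem \ref{thm:main} and the two corollaries in \S \ref{s:main}. The construction for Theorem \ref{thm:sharp} is given in \S \ref{s:sharp}.

\section{Preliminaries} \label{s:prelim}

\noindent Unless stated otherwise, all constants depend only on $d$, including those implicit in $\lesssim$, $\gtrsim$, $\sim$ and $O(\cdot)$. Logarithms are to base $2$, and $k$ is a positive integer. A subset of a locally $k$-distance set is again one, and we use this without comment.

The dual norm is also written $\|\cdot\|$, and a \textit{unit functional} is a linear functional of norm $1$. For each $v \neq 0$, fix a unit functional $J(v)$ with $J(v)(v) = \|v\|$, in such a way that $J(-v) = -J(v)$. Put $p_z(x) := \|x-z\|$. Since $J(x-z)(y-z) \leq p_z(y)$, and likewise with $x$ and $y$ exchanged, we have
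\begin{equation} \label{eq:subgradient}
    J(x-z)(y-x) \leq p_z(y) - p_z(x) \leq J(y-z)(y-x)
\end{equation}
for all $x,y \neq z$. Hence, if both $J(x-z)$ and $J(y-z)$ are within $\eta$ of a functional $f$, then
\begin{equation} \label{eq:linear}
    \big| p_z(y) - p_z(x) - f(y-x) \big| \leq \eta \|y-x\|.
\end{equation}

We use three standard facts about a $d$-dimensional normed space. For $0 < \eta \leq 1$, a ball of radius $r$ can be partitioned into at most $(5/\eta)^d$ sets of diameter at most $\eta r$. A set of unit vectors at mutual distances at least $\eta$ has at most $(1+2/\eta)^d$ elements. Finally, by Auerbach's lemma, there are unit functionals $e_1,\dots,e_d$ with
\begin{equation} \label{eq:auerbach}
    \|v\| \leq d \max_{1 \leq i \leq d} |e_i(v)| \qquad \text{for all } v.
\end{equation}
Two constants are fixed for the rest of the paper:
\begin{equation*}
    \theta := \frac{5^{-d-1}}{2} \qquad \text{and} \qquad \eps := \frac{\theta}{4(d+1)}.
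\end{equation*}

\begin{lem} \label{lem:independent}
    Let $f$ and $f' = f + \delta g$ be unit functionals, where $\|g\| = 1$ and $0 < \delta \leq \frac12$. Then $\dist(g, \R f) \geq \frac12$.
\end{lem}

\begin{proof}
    Suppose that $\|g - \lambda f\| < \frac12$. Then $\frac12 < |\lambda| < \frac32$, so $1 + \delta\lambda > 0$ and
    \begin{equation*}
        \delta |\lambda| = \big| \|f'\| - \|(1+\delta\lambda) f\| \big| \leq \|f' - (1+\delta\lambda) f\| = \delta \|g - \lambda f\| < \delta/2,
    \end{equation*}
    which is a contradiction.
\end{proof}

The next lemma is the dyadic decomposition familiar from orthogonal range searching \cite{bentley}.

\begin{lem} \label{lem:products}
    Let $\phi_1,\dots,\phi_t$ be real functions on a set $A$ with $|A| \leq 2^h$, where $h$ is a positive integer. Then
    \begin{equation*}
        \big\{ (x,y) \in A \times A : \phi_j(x) < \phi_j(y) \text{ for all } j \big\}
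    \end{equation*}
    is the union of a finite family of nonempty products $P_i \times Q_i$ such that each point of $A$ lies in $P_i$ for at most $h^t$ indices $i$, and in $Q_i$ for at most $h^t$ indices $i$.
\end{lem}

\begin{proof}
    For $t=1$, label the values of $\phi_1$ in increasing order by binary words of length $h$. For each word $u$ of length less than $h$, let $P_u$ and $Q_u$ consist of the points whose label begins with $u0$ and $u1$, respectively. For general $t$, choose one such product for each $\phi_j$ in all possible ways, intersect them, and discard the empty intersections.
\end{proof}

\section{Sets whose differences lie close to a subspace} \label{s:flat}

\noindent The proof of the first lemma takes pins inside the set so that each new gradient controls one more direction. Altaf, Bushling and Wilson \cite[\S\S 4--5]{abw} used this technique to bound the packing dimension of distance sets for polyhedral and $C^1$ norms. Here it is combined with repeated pigeonholing on spheres, as in \cite{polyanskii}, and \eqref{eq:linear} takes the place of any regularity of the norm.

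\begin{lem} \label{lem:flat}
    Let $S$ be a locally $k$-distance set, let $V \subseteq \R^d$ be a subspace of dimension $m$, and put $\theta_m := 5^{-m}/2$. If $\dist(y-x,V) \leq \theta_m \|y-x\|$ for all $x,y \in S$, then $|S| \lesssim k^m$.
\end{lem}

\begin{proof}
    We use induction on $m$. If $m = 0$, the hypothesis forces $|S| \leq 1$. Let $m \geq 1$, write $\eta := \theta_m \leq \frac{1}{10}$, and fix $z \in S$. Partition $S \setminus \{z\}$ into $O(k)$ classes, on each of which $p_z$ is constant and $J(x-z)$ stays in a set of diameter at most $\eta$.

    Let $T$ be a class, take $x_0 \in T$, and put $f := J(x_0-z)$. Some $u \in V$ is within $\eta$ of $(x_0-z)/\|x_0-z\|$. It satisfies $f(u) \geq 1-\eta$ and $\|u\| \leq 1+\eta$, so $V' := V \cap \ker f$ has dimension $m-1$. Now let $v = (y-x)/\|y-x\|$ for distinct $x,y \in T$. By \eqref{eq:linear}, $|f(v)| \leq \eta$. Choose $v' \in V$ within $\eta$ of $v$. Then $|f(v')| \leq 2\eta$ and $v' - \frac{f(v')}{f(u)} u \in V'$, whence
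    \begin{equation*}
        \dist(v,V') \leq \eta + 2\eta \, \frac{1+\eta}{1-\eta} \leq 5\eta = \theta_{m-1}.
    \end{equation*}
    By induction $|T| \lesssim k^{m-1}$, and summing over the classes finishes the proof.
\end{proof}

\begin{cor} \label{cor:flat}
    Let $S$ be a locally $k$-distance set, and let $f$ and $g$ be unit functionals.
    \begin{enumerate}[label={\normalfont (\alph*)}]
        \item We have $|S| \lesssim k^d$.
        \item If $|f(v)| \leq \theta\|v\|$ for all $v \in S-S$, then $|S| \lesssim k^{d-1}$.
        \item If $\dist(g,\R f) \geq \frac12$ and $|f(v)|, |g(v)| \leq \theta\|v\|$ for all $v \in S-S$, then $|S| \lesssim k^{d-2}$.
    \end{enumerate}
\end{cor}

\begin{proof}
    Note that $5\theta \leq \theta_m$ for all $m \leq d$. Apply Lemma \ref{lem:flat} with $V = \R^d$ for (a), and with $V = \ker f$ for (b), where $\dist(v,V) = |f(v)|$. For (c), take $V = \ker f \cap \ker g$. By duality, $\dist(v,V)$ is the maximum of $af(v) + bg(v)$ subject to $\|af+bg\| \leq 1$. This constraint implies $|b| \leq 2$ and then $|a| \leq 3$, so $\dist(v,V) \leq 5\theta\|v\|$ for $v \in S-S$.
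\end{proof}

We need two consequences of part (b). The first says that a bisector contains few points at which the two norming functionals disagree, however small the scale $\delta$ of the disagreement.

\begin{lem} \label{lem:bisector}
    Let $x,y \in \R^d$, let $f$ be a functional, and let $\delta > 0$. Let $B \subset \R^d \setminus \{x,y\}$ be a locally $k$-distance set such that every $w \in B$ satisfies
    \begin{equation*}
        \|x-w\| = \|y-w\|, \qquad \|J(x-w) - f\| \leq \eps\delta, \qquad \|J(y-w) - f\| \geq \delta.
    \end{equation*}
    Then $|B| \leq C_1 k^{d-1}$, where $C_1$ depends only on $d$.
\end{lem}

\begin{proof}
    For $w,w' \in B$, inequality \eqref{eq:subgradient} for the pins $y$ and $x$ gives
    \begin{align*}
        J(y-w)(w-w') &\leq \|y-w'\| - \|y-w\| \\
        &= \|x-w'\| - \|x-w\| \leq J(x-w')(w-w').
    \end{align*}
    Therefore $(J(y-w) - f)(w-w') \leq \eps\delta\|w-w'\|$. If $g_w$ is the unit functional in the direction of $J(y-w) - f$, it follows that $g_w(w-w') \leq \eps\|w-w'\|$.

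    Partition $B$ into $O(1)$ classes, on each of which $g_w$ is within $\eps$ of one unit functional $g$. For $w,w'$ in the same class, $g(w-w') \leq 2\eps\|w-w'\|$. Exchanging $w$ and $w'$ gives $|g(w-w')| \leq \theta\|w-w'\|$, so Corollary \ref{cor:flat}(b) applies to each class.
\end{proof}

The second consequence compares the spacing of the distances from two pins. Given a positive integer $L$, list $\Delta_z(S)$ in increasing order and cut the list into runs of $L$ consecutive elements, the last run possibly being shorter. We call these runs the \textit{$L$-blocks} of $z$. The \textit{length} of a block is its largest element minus its smallest, and $\ell_{z,L}(x)$ denotes the length of the $L$-block containing $p_z(x)$. If $S$ is a locally $k$-distance set and $L \leq k$, there are at most $2k/L$ such blocks.

\begin{lem} \label{lem:blocks}
    Let $S$ be a locally $k$-distance set, let $z,w \in S$, and let $L$ be a positive integer with $L^2 \leq k$. Let $f$ be a unit functional and $B \subseteq S \setminus \{z,w\}$. Suppose that every $x \in B$ satisfies
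    \begin{equation*}
        \|J(x-z) - f\| \leq \tfrac{\theta}{4}, \qquad \|J(x-w) - f\| \leq \tfrac{\theta}{4}, \qquad \ell_{z,L}(x) > 2\ell_{w,L^2}(x).
    \end{equation*}
    Then $|B| \lesssim k^d/L$.
\end{lem}

\begin{proof}
    Classify $x \in B$ by the $L^2$-block of $w$ containing $p_w(x)$, and by the position of $p_z(x)$ in the list $\Delta_z(S)$, taken modulo $L$. There are at most $2k/L$ classes. Write $x < y$ if $f(y-x) > \theta\|y-x\|$. This is a strict partial order. If $x < y$ in $B$, then by \eqref{eq:linear} both $p_z(y) - p_z(x)$ and $p_w(y) - p_w(x)$ lie between $\frac34 f(y-x)$ and $\frac54 f(y-x)$.

    Suppose that $x < x' < x''$ lie in one class. The positions of $p_z(x)$, $p_z(x')$, $p_z(x'')$ increase by at least $L$ at each step, so the $L$-block containing $p_z(x')$ lies between $p_z(x)$ and $p_z(x'')$. Hence
    \begin{equation*}
        \ell_{z,L}(x') \leq p_z(x'') - p_z(x) \leq \tfrac53 \big( p_w(x'') - p_w(x) \big) \leq \tfrac53 \, \ell_{w,L^2}(x'),
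    \end{equation*}
    contrary to the hypothesis. Each class is therefore a union of two antichains, namely its minimal elements and the rest. An antichain has $O(k^{d-1})$ points by Corollary \ref{cor:flat}(b).
\end{proof}

\section{Establishing the existence of rich bisectors} \label{s:bisectors}

\noindent Suppose that many pins $w$ see a set $A$ through nearly the same functional $f$, while one pin $z$ sees it through functionals that deviate from $f$ in a direction $g$. For a given $w$, we show that most of the points $x$ in question have a neighbor in the direction of $g$ on the same sphere about $w$. The content of the next proposition is that the neighbor can be chosen without knowing $w$, at a small cost.

\begin{prop} \label{prop:rich}
    Let $S$ be a locally $k$-distance set of $n \geq 2$ points, let $z \in S$, and let $A \subseteq S \setminus \{z\}$. Let $f,g$ be unit functionals with $\dist(g,\R f) \geq \frac12$, and let $0 < \delta \leq \theta/4$. Suppose that, for every $x \in A$,
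    \begin{equation} \label{eq:far-pin}
        J(x-z) = f + \delta_x g_x, \qquad \delta \leq \delta_x \leq \tfrac{\theta}{4}, \qquad \|g_x\| = 1, \qquad \|g_x - g\| \leq \eps.
    \end{equation}
    Let $H \subseteq A \times S$ be a set of pairs $(x,w)$ with $x \neq w$ and $\|J(x-w) - f\| \leq \eps\delta$. Let $L$ be a positive integer with $L^2 \leq k$, and put $\Lambda := \lceil \log n \rceil^{2d+2}$.

    Then there are a map $x \mapsto y(x)$ from a subset of $A$ to $A$ and a set $H' \subseteq H$ with
    \begin{equation} \label{eq:rich-size}
        |H'| \geq \frac{1}{L^3\Lambda^2} \left( |H| - \frac{C_2 \, n k^d}{L} \right),
    \end{equation}
    where $C_2$ depends only on $d$, such that every $(x,w) \in H'$ satisfies
    \begin{equation} \label{eq:rich}
        \|y(x) - w\| = \|x-w\| \qquad \text{and} \qquad g(y(x)-x) \geq \frac{\theta}{d} \, \|y(x)-x\| > 0.
    \end{equation}
\end{prop}

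\begin{proof}
    \textit{Step 1: A relation that does not depend on $w$.} Let $\Gamma$ be the open cone of vectors $v$ with
    \begin{equation*}
        g(v) > \theta |e_i(v)| \quad (1 \leq i \leq d) \qquad \text{and} \qquad \eps\delta \, g(v) > \theta |f(v)|.
    \end{equation*}
    It is defined by $2d+2$ strict linear inequalities. By \eqref{eq:auerbach} and the choice of $\eps$, every $v \in \Gamma$ satisfies
    \begin{equation} \label{eq:cone}
        0 < \|v\| \leq \frac{d}{\theta} \, g(v) \qquad \text{and} \qquad |f(v)| + \eps\delta\|v\| \leq \frac{\delta}{4} \, g(v).
    \end{equation}
    For $x,y \in A$, write $x \prec y$ if $y - x \in \Gamma$ and $p_z(x), p_z(y)$ lie in the same $L$-block of $z$. In that case, with $v = y-x$, we have $g(v) - \eps\|v\| > 0$ by \eqref{eq:cone}. Using \eqref{eq:subgradient}, \eqref{eq:far-pin} and \eqref{eq:cone}, we obtain
    \begin{equation} \label{eq:z-increment}
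        \ell_{z,L}(y) \geq p_z(y) - p_z(x) \geq f(v) + \delta \big( g(v) - \eps\|v\| \big) \geq \frac{3\delta}{4} \, g(v) > 0.
    \end{equation}

    Apply Lemma \ref{lem:products} separately to the points of $A$ belonging to each $L$-block of $z$. This writes the relation $\prec$ as a union of nonempty products $P_i \times Q_i$, with each point in at most $\Lambda$ of the $P_i$ and at most $\Lambda$ of the $Q_i$. For each $x$ lying in some $P_i$, choose an index $i$ with $x \in P_i$ uniformly at random, and then choose $y(x) \in Q_i$ uniformly at random. Since $x \prec y(x)$, the second condition in \eqref{eq:rich} always holds.

    Fix $w \in S$ and put $A_w := \{x : (x,w) \in H\}$. We claim that all but $O(k^d/L)$ points $x \in A_w$ lie in some $P_i$ and satisfy
    \begin{equation} \label{eq:probability}
        \mathbb{P} \big( p_w(y(x)) = p_w(x) \big) \geq \frac{1}{L^3\Lambda^2}.
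    \end{equation}
    Granting this, let $H'$ be the set of $(x,w) \in H$ for which $y(x)$ is defined and $p_w(y(x)) = p_w(x)$. Summing over $w$ shows that the expectation of $|H'|$ is at least the right side of \eqref{eq:rich-size}, which proves the proposition. It remains to prove the claim.

    \smallskip
    \textit{Step 2: The pin $w$ sees few distances on each $Q_i$.} Let
    \begin{equation*}
        B := \big\{ x \in A_w : \ell_{z,L}(x) \leq 2\ell_{w,L^2}(x) \big\}.
    \end{equation*}
    By Lemma \ref{lem:blocks}, $|A_w \setminus B| \lesssim k^d/L$. Call an index $i$ \textit{active} if both $P_i$ and $Q_i$ meet $B$. For an active $i$, fix $x \in P_i \cap B$ and put $\ell := \ell_{z,L}(x)$. Every $y \in Q_i \cap B$ has $x \prec y$, so $\ell_{z,L}(y) = \ell > 0$. By \eqref{eq:linear}, \eqref{eq:cone} and \eqref{eq:z-increment},
    \begin{equation*}
        |p_w(y) - p_w(x)| \leq |f(y-x)| + \eps\delta\|y-x\| \leq \frac{\delta}{4} \, g(y-x) \leq \frac{\ell}{3}.
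    \end{equation*}
    Thus $p_w(Q_i \cap B)$ lies in an interval of length $\ell$. Each $L^2$-block of $w$ that meets $p_w(Q_i \cap B)$ has length at least $\ell/2$, by the definition of $B$. Distinct blocks span disjoint intervals, so there are at most four such blocks. Consequently
    \begin{equation} \label{eq:few-values}
        |p_w(Q_i \cap B)| \leq 4L^2 \qquad \text{for every active } i.
    \end{equation}

    Put $\eta := 1/(L^3\Lambda)$. Call $y \in B$ \textit{rare} if there is an active $i$ with $y \in Q_i$ such that fewer than $\eta|Q_i|$ points $y' \in Q_i \cap B$ have $p_w(y') = p_w(y)$. By \eqref{eq:few-values} and Corollary \ref{cor:flat}(a), the number of rare points is at most
    \begin{equation*}
        \sum_i 4L^2 \eta |Q_i| \leq 4L^2\eta\Lambda n = \frac{4n}{L} \lesssim \frac{k^d}{L}.
    \end{equation*}

    \smallskip
    \textit{Step 3: Most points have a neighbor that is not rare.} Call $x \in B$ \textit{good} if there is $y \in B$, not rare, with $x \prec y$ and $p_w(y) = p_w(x)$. Then $(x,y) \in P_i \times Q_i$ for some $i$, which is active. This index is chosen for $x$ with probability at least $1/\Lambda$, and at least $\eta|Q_i|$ points of $Q_i$ are at distance $p_w(x)$ from $w$. So every good point satisfies \eqref{eq:probability}.

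    Consider the points of $B$ that are neither good nor rare. Classify them by the value of $p_w$ and by the $L$-block containing the value of $p_z$. There are at most $2k^2/L$ classes. Let $x,y$ be distinct points of one class, and put $v := y-x$. By \eqref{eq:linear},
    \begin{equation*}
        |f(v)| \leq \eps\delta\|v\| \leq \theta\|v\|.
    \end{equation*}
    If $g(v) > \theta\|v\|$, then the first of these inequalities shows that $v \in \Gamma$. This would give $x \prec y$ and make $x$ good. Hence $g(v) \leq \theta\|v\|$, and by symmetry $|g(v)| \leq \theta\|v\|$. By Corollary \ref{cor:flat}(c), each class has $O(k^{d-2})$ points, so the classes together have $O(k^d/L)$ points. All but $O(k^d/L)$ points of $A_w$ are therefore good, as claimed.
\end{proof}

\section{Proof of Theorem \ref{thm:inverse}} \label{s:inverse}

\noindent Throughout this section, $S$ is a locally $k$-distance set of $n$ points, with $d, k \geq 2$. A \textit{graph} is a nonempty set $G$ of ordered pairs of distinct points of $S$. Its \textit{rows} and \textit{columns} are the sets of its pairs with a given first or second entry, respectively. We write $G_x := \{w : (x,w) \in G\}$ and $G^T := \{(w,x) : (x,w) \in G\}$. A graph is \textit{narrow} if the set of functionals $J(x-w)$ with $(x,w) \in G$ has diameter at most $\theta/4$.

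\begin{defn}[Twins and rank]
    A \textit{twin} of $x$ in $G$ is a point $y \in S \setminus \{x\}$ with $\|y-w\| = \|x-w\|$ for all $w \in G_x$. Its \textit{direction} is $(y-x)/\|y-x\|$. Let $\depth G$ be the largest integer $a \geq 0$ such that every $x$ with $G_x \neq \varnothing$ has $a$ twins whose directions are at mutual distances at least $\theta/(2d)$. The \textit{rank} of $G$ is
    \begin{equation*}
        \rank G := \depth G + \depth G^T.
    \end{equation*}
\end{defn}

A twin in $G$ remains a twin in every subgraph, so neither depth decreases on passing to a subgraph. By the packing bound in \S \ref{s:prelim},
\begin{equation} \label{eq:rank-bound}
    \rank G \leq N := 2(1+4d/\theta)^d.
\end{equation}

\begin{lem} \label{lem:increment}
    There is $C_0 \geq 1$, depending only on $d$, with the following property. Suppose that
    \begin{equation*}
        0 < \sigma \leq \frac{1}{2\log k}, \qquad k \geq \sigma^{-C_0}, \qquad n \geq \sigma k^d,
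    \end{equation*}
    and let $G$ be a narrow graph with $|G| \geq \sigma n^2$. Then at least one of the following holds.
    \begin{enumerate}[label={\normalfont (\arabic*)}]
        \item One functional norms at least $\sigma^{C_0} n^2$ pairs of $G$.
        \item There is a graph $G' \subseteq G$ with $|G'| \geq \sigma^{C_0} n^2$ and $\rank G' > \rank G$.
    \end{enumerate}
\end{lem}

\begin{proof}
    Since $\sigma \leq \frac12$, any constant depending only on $d$ can be absorbed into a power of $\sigma$ by enlarging $C_0$.

    \smallskip
    \textit{Step 1: Choosing the scale.} Repeatedly delete any nonempty row or column that has fewer than $\sigma n/4$ remaining pairs. There are at most $2n$ deletions. We are left with $G_1 \subseteq G$ such that $|G_1| \geq \sigma n^2/2$ and every nonempty row and column of $G_1$ has at least $\sigma n/4$ pairs. Put
    \begin{equation*}
        \mathcal{J} := \{J(x-w) : (x,w) \in G_1\}, \qquad M := (5/\eps^2)^d, \qquad \tau := \frac{\sigma^2}{128M}.
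    \end{equation*}
    Let $\delta \geq 0$ be the least radius for which some closed ball centered at a point of $\mathcal{J}$ contains $J(x-w)$ for at least $\tau n^2$ pairs $(x,w) \in G_1$. The minimum exists because $\mathcal{J}$ is finite, and $\delta \leq \theta/4$ because $G$ is narrow. If $\delta = 0$, then (1) holds. Assume that $\delta > 0$.

    Partition such a ball into at most $M$ sets of diameter at most $\eps^2\delta$. This gives $f \in \mathcal{J}$ and $H_0 \subseteq G_1$ with $|H_0| \geq \tau n^2/M$ and
    \begin{equation} \label{eq:H0}
        \|J(x-w) - f\| \leq \eps^2\delta \qquad \text{for all } (x,w) \in H_0.
    \end{equation}
    Call $(x,w) \in G_1$ \textit{near} if $\|J(x-w) - f\| < \delta$, and \textit{far} otherwise. By the minimality of $\delta$, fewer than $\tau n^2$ pairs are near.

    \smallskip
    \textit{Step 2: Choosing the pin.} Call a row or column of $G_1$ \textit{crowded} if it has at least $\sigma n/8$ near pairs. There are at most $8\tau n/\sigma$ crowded rows, and the same bound holds for columns. The number of pairs lying in both a crowded row and a crowded column is therefore at most
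    \begin{equation*}
        \frac{64\tau^2n^2}{\sigma^2} = \frac{\tau n^2}{2M}.
    \end{equation*}
    So at least $\tau n^2/(4M)$ pairs of $H_0$ lie in uncrowded rows, or at least that many lie in uncrowded columns. Since $J$ is odd, transposing all graphs and replacing $f$ by $-f$ exchanges these two cases, and it does not affect the statement of the lemma. We may thus assume that the set $H_1$ of pairs of $H_0$ in uncrowded rows has $|H_1| \geq \tau n^2/(4M)$.

    For each $(x,w) \in H_1$ there are at least $\sigma n/8$ points $z$ such that $(x,z)$ is a far pair of $G_1$. By averaging, one point $z$ serves for at least $\sigma|H_1|/8$ pairs of $H_1$. Whenever $(x,z)$ is a far pair of $G_1$, we can write $J(x-z) = f + \delta_x g_x$ with $\|g_x\| = 1$ and $\delta \leq \delta_x \leq \theta/4$. Partition these points $x$ into $O(1)$ classes, on each of which $g_x$ stays in a set of diameter at most $\eps$. For one class $A_1$, the set $H_2 := H_1 \cap (A_1 \times S)$ satisfies
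    \begin{equation*}
        |H_2| \geq c \, \sigma^3n^2,
    \end{equation*}
    where $c > 0$ depends only on $d$. Take $x_0 \in A_1$ and put $g := g_{x_0}$. Then \eqref{eq:far-pin} holds on $A_1$, and $\dist(g,\R f) \geq \frac12$ by Lemma \ref{lem:independent}.

    Let $A$ be the set of $x \in A_1$ whose row in $H_2$ has more than $C_1k^{d-1}$ pairs, with $C_1$ as in Lemma \ref{lem:bisector}, and put $H := H_2 \cap (A \times S)$. This discards at most $C_1nk^{d-1} \leq C_1n^2/(\sigma k)$ pairs. Since $k \geq \sigma^{-C_0}$, for large $C_0$ we have
    \begin{equation} \label{eq:H-size}
        |H| \geq \tfrac12 c \, \sigma^3n^2.
    \end{equation}

    \smallskip
    \textit{Step 3: The old twins.} We claim that if $x \in A$ and $y$ is a twin of $x$ in $G$ with direction $v$, then
    \begin{equation} \label{eq:old-twins}
        g(v) \leq 2\eps \leq \frac{\theta}{2d}.
    \end{equation}
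    Every $w \in H_x$ is equidistant from $x$ and $y$ and satisfies \eqref{eq:H0}. As $|H_x| > C_1k^{d-1}$, Lemma \ref{lem:bisector}, with $\eps\delta$ in place of $\delta$, shows that some $w \in H_x$ has $\|J(y-w) - f\| < \eps\delta$. The right-hand inequality in \eqref{eq:subgradient} for the pin $w$ gives $J(y-w)(v) \geq 0$, and hence $f(v) \geq -\eps\delta$.

    We also have $z \in G_x$, so $p_z(y) = p_z(x)$. The left-hand inequality in \eqref{eq:subgradient} for the pin $z$ gives $f(v) + \delta_xg_x(v) \leq 0$. Therefore $g_x(v) \leq \eps\delta/\delta_x \leq \eps$, and \eqref{eq:old-twins} follows from $\|g_x - g\| \leq \eps$.

    \smallskip
    \textit{Step 4: A new twin.} Put $L := \lceil 4C_2/(c \, \sigma^4) \rceil$, with $C_2$ as in Proposition \ref{prop:rich}. For large $C_0$ we have $L^2 \leq k$, and
    \begin{equation*}
        \frac{C_2 \, nk^d}{L} \leq \frac{C_2 \, n^2}{\sigma L} \leq \tfrac14 c \, \sigma^3n^2.
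    \end{equation*}
    Apply Proposition \ref{prop:rich} and let $G' := H'$. Corollary \ref{cor:flat}(a) gives $\Lambda \lesssim (\log k)^{2d+2} \leq \sigma^{-2d-2}$. By \eqref{eq:rich-size} and \eqref{eq:H-size},
    \begin{equation*}
        |G'| \geq \frac{c \, \sigma^3n^2}{4L^3\Lambda^2} \gtrsim \sigma^{4d+19}n^2,
    \end{equation*}
    so $|G'| \geq \sigma^{C_0}n^2$ for large $C_0$.

    If $G'_x \neq \varnothing$, then $x \in A$, and by \eqref{eq:rich} the point $y(x)$ is a twin of $x$ in $G'$ whose direction $v'$ has $g(v') \geq \theta/d$. By \eqref{eq:old-twins}, $v'$ is at distance at least $\theta/(2d)$ from the direction of every twin of $x$ in $G$. Hence $\depth G' \geq \depth G + 1$. Since also $\depth (G')^T \geq \depth G^T$, alternative (2) holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inverse}]
    Let $n := |S|$. From $n^2 \geq |G|$ we get $n \geq k^d/K$, and Corollary \ref{cor:flat}(a) gives $|G| \gtrsim n^2/K$. Partitioning the dual unit ball into $O(1)$ sets of diameter at most $\theta/4$, we find a narrow graph $G^{(0)} \subseteq G$ with $|G^{(0)}| \gtrsim n^2/K$. Since $K\log k \geq 2$, there is $C' \geq 1$, depending only on $d$, such that $\sigma_0 := (K\log k)^{-C'}$ satisfies
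    \begin{equation*}
        \sigma_0 \leq \frac{1}{2\log k}, \qquad n \geq \sigma_0k^d, \qquad |G^{(0)}| \geq \sigma_0n^2.
    \end{equation*}
    Define $\sigma_{j+1} := \sigma_j^{C_0}$, and put $\rho := \sigma_{N+1}$, where $N$ is the integer in \eqref{eq:rank-bound}. It is enough to find a functional that norms at least $\rho^{2d}k^{2d}$ pairs of $G$.

    If $k < 1/\rho$, a functional norming a single pair will do. Suppose that $k \geq 1/\rho$. Starting from $j = 0$, apply Lemma \ref{lem:increment} to $G^{(j)}$ with $\sigma = \sigma_j$, and let $G^{(j+1)}$ be the resulting subgraph whenever (2) holds. The hypotheses of the lemma are met for every $j \leq N$. By \eqref{eq:rank-bound} the rank cannot increase $N+1$ times, so (1) holds for some $j \leq N$. One functional then norms at least
    \begin{equation*}
        \sigma_{j+1}n^2 \geq \rho \, \sigma_0^2 \, k^{2d} \geq \rho^{2d}k^{2d}
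    \end{equation*}
    pairs of $G$.
\end{proof}

\section{Proof of Theorem \ref{thm:main} and the corollaries} \label{s:main}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:swanepoel}]
    We show by induction on $d$ that there is $\gamma_d \in (0,1]$ such that, for any $d$-dimensional norm that is not flagged, every locally $k$-distance set $S$ satisfies
    \begin{equation} \label{eq:power-saving}
        |S| \lesssim k^{d-\gamma_d}.
    \end{equation}
    Corollary \ref{cor:swanepoel} is immediate from this. Theorem \ref{thm:main} follows, with $c_d = \gamma_d/d^2$, by taking $k = \max_{z \in S} |\Delta_z(S)|$.

    For $d = 1$ there is no such norm, and we set $\gamma_1 := 1$. Let $d \geq 2$. We may assume that $n := |S| \geq 2$ and, by Corollary \ref{cor:flat}(a), that $k \geq 2$. Put $K := \max\{2, \, 2k^{2d}/n^2\}$. There are at least $n^2/2 \geq k^{2d}/K$ ordered pairs of distinct points of $S$. Apply Theorem \ref{thm:inverse} to all of them and average over the second entry, using $n \lesssim k^d$. We obtain a unit functional $f$ and a point $w \in S$ such that
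    \begin{equation} \label{eq:A-lower}
        A := \big\{ x \in S \setminus \{w\} : f(x-w) = \|x-w\| \big\} \qquad \text{has} \qquad |A| \gtrsim \frac{k^d}{(K\log k)^C}.
    \end{equation}

    The set $A - w$ lies in the cone over the face $F := \{v : \|v\| = f(v) = 1\}$. If $F$ is not a facet, this cone lies in a hyperplane, and $|A| \lesssim k^{d-1}$ by Corollary \ref{cor:flat}(b). If $F$ is a facet, then the restriction of the norm to $\ker f$ is not flagged, by Definition \ref{def:flag}. Since $f(x-w) \in \Delta_w(S)$ for $x \in A$, the set $A$ is covered by $k$ translates of $\ker f$. By induction, each contains $O(k^{d-1-\gamma_{d-1}})$ points of $A$. In both cases $|A| \lesssim k^{d-\gamma_{d-1}}$.

    Comparison with \eqref{eq:A-lower} gives $(K\log k)^C \gtrsim k^{\gamma_{d-1}}$, and so $K \gtrsim k^{\gamma_{d-1}/(2C)}$. By the definition of $K$ and Corollary \ref{cor:flat}(a), we have $n \lesssim k^d/\sqrt{K}$. This proves \eqref{eq:power-saving} with $\gamma_d := \gamma_{d-1}/(4C)$.
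\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:well}]
    Take $c_d' := 1/(4dC)$, with $C$ as in Theorem \ref{thm:inverse}, and fix $\sigma \in (0,1)$. In this proof, implied constants may also depend on $E$, on $\sigma$ and on the norm. Choose $s > 0$ such that $E$ meets every translate of $[0,s)^d$. For a large $R$ as in the hypothesis, choose an integer $m \sim R$ such that $Q := [0,ms)^d$ has diameter at most $R$. Divide $Q$ into $m^d$ cubes of side $s$, and form $S$ by taking one point of $E$ from each. Then $S$ is a locally $k$-distance set with $k := \lfloor R^{1+c_d'} \rfloor$.

    Theorem \ref{thm:inverse} applies to any set of at least $\sigma m^{2d}$ pairs of distinct points of $S$, with $K \sim R^{2dc_d'}$. For this $K$ we have $(K\log k)^C \lesssim R^{1/2}(\log R)^C$. Apply the theorem repeatedly, each time removing the pairs normed by the functional found. Since $k \gtrsim m$, after $t = o(R)$ steps we have functionals $f_1,\dots,f_t$ that together norm all but at most $\sigma m^{2d}$ pairs of distinct points. Let $U_j := \{v : f_j(v) = \|v\|\}$, a closed convex cone.

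    Let $u,u'$ be independent uniform points of $Q$, and compare them with the points of $S$ in the same cubes. With probability at least $1 - \sigma - m^{-d}$, the vector $u-u'$ is within distance $O(1)$ of some $U_j$. By convexity, the points of $Q-Q$ that lie outside $U_j$ but within $O(1)$ of it have volume $O(R^{d-1})$. The density of $u-u'$ is $O(R^{-d})$, so
    \begin{equation*}
        \mathbb{P}\big( u-u' \in U_1 \cup \dots \cup U_t \big) \geq 1 - \sigma - m^{-d} - O(t/R) = 1 - \sigma - o(1).
    \end{equation*}
    Let $\Omega$ be the union of the cones over the facets of the unit ball, of which there are at most countably many. Each $U_j$ is either contained in $\Omega$ or has measure zero. The probability that $u-u' \in \Omega$ does not depend on $R$, because $\Omega$ is a cone. Letting $R \to \infty$ and then $\sigma \to 0$ shows that this probability is $1$. Since the density of $u-u'$ is positive near the origin, $\Omega$ has full measure.
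\end{proof}

\section{Proof of Theorem \ref{thm:sharp}} \label{s:sharp}

\noindent The lower bound is Corollary \ref{cor:flat}(a). For the upper bound, fix an integer $m \geq 2$. We show by induction that a $d$-dimensional space with a flagged norm contains $m^d$ points with at most $d(m-1)$ distances. For $d = 1$, take an arithmetic progression.

For $d \geq 2$, let $F$ be a facet as in Definition \ref{def:flag} and let $V$ be the linear hyperplane parallel to it. By induction there is $S' \subset V$ with $m^{d-1}$ points and at most $(d-1)(m-1)$ distances. Choose $u$ in the relative interior of $F$, and $r > 0$ such that $\|u+h\| = 1$ for all $h \in V$ with $\|h\| \leq r$. Put $T := (\diam S')/r$ and
\begin{equation*}
    S := \big\{ jTu + x : j \in \{0,\dots,m-1\},\ x \in S' \big\}.
\end{equation*}
Then $|S| = m^d$. For $j > j'$ and $x,x' \in S'$,
\begin{equation*}
    \big\| (j-j')Tu + x - x' \big\| = (j-j')T \left\| u + \frac{x-x'}{(j-j')T} \right\| = (j-j')T.
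\end{equation*}
So $\Delta(S) = \Delta(S') \cup \{T,2T,\dots,(m-1)T\}$, which completes the induction. Taking $m = \lceil n^{1/d} \rceil$ and passing to a subset of $n$ points gives $D(n) \leq d(m-1) \leq d \, n^{1/d}$. \qed

\medskip

The value of $c_d$ given by our proof is effective but extremely small, mainly because of the number of iterations allowed by \eqref{eq:rank-bound}. The best possible value is at most $\frac{1}{d-1} - \frac1d$. Indeed, the norm whose unit ball is the product of a disc and $[-1,1]^{d-2}$ is not flagged, and it restricts to the maximum norm on a hyperplane. We leave open whether every norm that is not flagged satisfies $D(n) \geq n^{1/(d-1)-o(1)}$. For $d = 2$ this would mean nearly linearly many distances for every strictly convex norm.

\end{document}
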